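# On the continuity of the temperature in local and nonlocal Stefan problems with an arbitrary enthalpy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the equation $\partial_t^\alpha\beta(u)-\operatorname{div}A(x,t,u,\nabla u)\ni f$ with $0<\alpha\le1$. The enthalpy $\beta$ is any coercive maximal monotone graph, and the flux has $p$-growth, $p\ge2$, with merely measurable coefficients. We prove that the temperature $u$ of every bounded weak solution is continuous in every space dimension, with a modulus that does not depend on the shape of $\beta$. For $\alpha=1$ this answers the question left open by DiBenedetto and Vespri, who treated the Laplacian. For $\alpha<1$ it covers Stefan problems with memory. The proof uses one family of entropy inequalities in two ways. Convolution with the resolvent kernel shows that high level sets are thin at almost every instant. Integration in time then removes the enthalpy from the estimate and gives decay across scales.

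## 1 Introduction

Heat conduction with changes of phase is described by the inclusion $\partial_t\beta(u)-\operatorname{div}A\ni f$, in which each jump of the graph $\beta$ represents a latent heat. Equations of the same type govern saturations in porous media. In that setting little is known about the singularities of $\beta$, so one wants results that do not depend on them; see the survey [7].

For a single jump, continuity of $u$ was proved in [4, 5, 15, 20]. DiBenedetto and Vespri [8] took up arbitrary coercive graphs. They obtained continuity for general operators of quadratic growth in dimension $d=2$. For $d\ge3$ their proof uses radial comparison functions and requires the Laplacian, and general operators were left open. An extension to certain linear operators is given in [11]. Gianazza and Liao [10] treated general operators with $p\ge2$ and finitely many transition temperatures. In the third part of their work they allow general graphs, as far as we know under the condition $p\ge d$. To our knowledge, the problem has remained open for $2\le p<d$, including the case of quadratic growth in three dimensions.

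Replacing $\partial_t$ by a Caputo derivative leads to Stefan problems with memory [16]. Hölder estimates for linear equations with memory and rough coefficients are proved in [1, 13, 19]. Bounded weak solutions of degenerate equations are constructed in [17]. We know of no continuity theorem in this setting that allows rough coefficients and a jump of $\beta$.

We prove continuity for all coercive graphs, all $d$, all $p\ge2$ and all $\alpha\in(0,1]$. The starting point is the method used by Fritz, Süli and Wohlmuth [9] for a polymer model with memory. They pass a convex entropy through the nonlocal derivative by the fundamental identity (see also [12, 18]), and they observe that the result may be either convolved with the resolvent kernel or integrated. Their compactness lemma rests on the fact that the convolution is still available when the nonlocal derivative is controlled only as a measure. We use a localised, one-sided form of this inversion instead of the lemma itself.

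The alternative on coaxial cylinders and, for $\alpha=1$, Steps 1 and 2 below follow [6, 8]. The use of the nonlocal remainder as a favourable term comes from [1], and the absorption argument in Step 2 is the energy method of [3]. The new ingredients are the choice of levels and time windows in Step 3, and its combination in Step 4 with a time-averaged version of Landis's growth lemma for thin sets [14].

Section 2 introduces the model, the inversion formula and the entropy inequality. Section 3 contains the main result, Theorem 1, and its proof. It also contains Theorem 2, which shows that coercivity cannot be omitted. Section 4 lists some remaining questions.

## 2 Preliminaries

### 2.1 Definitions

Let $\Omega\subset\mathbb R^d$ be open, $\Omega_T=\Omega\times(0,T)$, $p\ge2$ and $\alpha\in(0,1]$. We take $d\ge2$, since the case $d=1$ follows by adding a dummy variable. We write
$$Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^{p/\alpha},t_0),\qquad Q_r(t_0)=Q_r(0,t_0).$$
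For $\alpha<1$ and $t>0$, put
$$k(t)=\frac{t^{-\alpha}}{\Gamma(1-\alpha)},\qquad \tilde k(t)=\frac{t^{\alpha-1}}{\Gamma(\alpha)},\qquad K(t)=-k'(t),$$
so that $k*\tilde k=1$. For $\alpha=1$, $k$ is the Dirac mass at $0$, and we set $\tilde k(t)=1$ and $k(t)=K(t)=0$ for $t>0$.

### 2.2 Modelling

The enthalpy $h$ and the temperature $u$ are related by $h\in\beta(u)$. The maximal monotone graph $\beta$ is called *coercive* if
$$(h_1-h_2)(u_1-u_2)\ge c_\beta|u_1-u_2|^2\qquad\text{whenever }h_i\in\beta(u_i),$$
for some $c_\beta>0$. After rescaling $u$ we may take $c_\beta=1$. Coercivity then says exactly that $\varphi=\beta^{-1}$ is a nondecreasing $1$-Lipschitz function on $\mathbb R$. The jumps of $\beta$ may be dense, and $\beta$ may have a singular continuous part.

We study
$$\partial_t\big(k*[h-h_0]\big)=\operatorname{div}A+f,\qquad u=\varphi(h),\tag{1}$$
where $A$ is any measurable vector field such that
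$$A\cdot\nabla u\ge c_0|\nabla u|^p,\qquad |A|\le c_1|\nabla u|^{p-1}\quad\text{a.e.}\tag{2}$$
Here $c_0,c_1>0$. No monotonicity of the flux in $\nabla u$ is needed. We call $d,p,\alpha,c_0,c_1$ the *data*. Constants $c,C>0$ depend only on the data, and no constant below depends on $\varphi$.

### 2.3 Function spaces

For $0\le v\in W^{1,p}_0(B_1)$ and $\lambda>0$ we have
$$\lambda^p|\{v\ge\lambda\}|^{1-1/d}\le C\int|\nabla v|^p,\qquad \int v^p\le C|\{v>0\}|^{p/d}\int|\nabla v|^p.\tag{3}$$
Both follow from the Sobolev inequality in $W_0^{1,1}$ applied to $v^p$. The Gagliardo–Nirenberg inequality $\|v\|_p\le C\|\nabla v\|_p^b\|v\|_1^{1-b}$, with $b=b(d,p)\in(0,1)$, gives
$$\int v^p\le C\Big(\int|\nabla v|^p+\int v\Big)\Big(\int v\Big)^{\vartheta},\qquad\vartheta=(p-1)(1-b)>0.\tag{4}$$

We need two further standard facts [6, Ch. I]. The first is De Giorgi's inequality: for $v\in W^{1,1}(B_2)$ and $\ell<\ell'$,
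$$(\ell'-\ell)\,|\{v>\ell'\}|\,|\{v\le\ell\}|\le C\int_{\{\ell<v<\ell'\}}|\nabla v|.\tag{5}$$
The second is the *iteration lemma*. If $0\le Y_{j+1}\le C_1C_2^{\,j}Y_j^{1+s}$ with $s>0$, and $Y_0$ is below a positive threshold depending only on $C_1,C_2,s$, then $Y_j\to0$.

### 2.4 Nonlocal derivative

Let $g$ be bounded on $(-\infty,t_b)$. We define the distribution $Dg$ by $\langle Dg,\xi\rangle=\int g\,D^*\xi$, where
$$D^*\xi(t)=\int_0^\infty(\xi(t)-\xi(t+s))K(s)\,ds\quad(\alpha<1),\qquad D^*\xi=-\xi'\quad(\alpha=1).$$
If $g=g_0$ for $t\le0$, then $Dg=\partial_t(k*[g-g_0])$. For $\xi\in C_c^\infty(\mathbb R)$ we have $D^*\xi\in L^1$ and
$$\|D^*\xi\|_\infty\le C\|\xi\|_{C^1},\qquad \|D(\xi g)-\xi Dg\|_{L^1(-\infty,t_b)}\le C\|\xi\|_{C^1}\|g\|_{L^1(-\infty,t_b)}.\tag{6}$$
Indeed, the commutator is $\xi'g$ if $\alpha=1$, and $\int_0^\infty(\xi(t)-\xi(t-s))g(t-s)K(s)\,ds$ otherwise.

For $\theta>0$, let $\pi_\theta$ be the Dirac mass at $\theta$ if $\alpha=1$. If $\alpha<1$, let it be the measure on $(\theta,\infty)$ with density
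$$\pi_\theta(s)=\int_0^\theta\tilde k(\tau)K(s-\tau)\,d\tau=\frac{\theta^\alpha}{\Gamma(\alpha)\Gamma(1-\alpha)\,s\,(s-\theta)^\alpha}.$$
It has mass one because $k*\tilde k=1$. From these formulae,
$$\pi_\theta((S,\infty))\le C(\theta/S)^\alpha\ \text{ for }S\ge2\theta,\qquad \frac2\theta\int_{\theta/2}^\theta\pi_{\theta'}\,d\theta'\ \text{ has density at most }\frac C\theta.\tag{7}$$
Set
$$J_\theta g(t)=\int_0^\theta\tilde k(s)g(t-s)\,ds,\qquad P_\theta g(t)=\int g(t-s)\,\pi_\theta(ds).$$
The function $k*(\tilde k\mathbf 1_{(0,\theta)})$ equals $1$ on $(0,\theta)$ and $\pi_\theta((s,\infty))$ at $s>\theta$. Its derivative is therefore $\delta_0-\pi_\theta$. This gives the *localised inverse convolution formula*
$$g=P_\theta g+J_\theta Dg.\tag{8}$$
Since $\tilde k\ge0$, an upper bound on $Dg$ can be inverted. If $Dg\le F$ in $\mathcal D'(I)$ with $F\in L^1_{\rm loc}(I)$, then
$$g(t)\le P_\theta g(t)+J_\theta F(t)\quad\text{for a.e. }t\text{ with }[t-\theta,t]\subset I.\tag{9}$$

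### 2.5 An entropy inequality with nonlocal derivatives

Let $B$ be a ball and $I=(t_a,t_b)$. A *normalised solution* in $B\times I$ is a measurable function $h$ on $B\times(-\infty,t_b)$ with the following properties:

- $h^-\le h\le h^+$ for constants $h^\pm$ with $h^+-h^-\le1$;
- $u=\varphi(h)\in L^p_{\rm loc}(I;W^{1,p}_{\rm loc}(B))$;
- $Dh=\operatorname{div}A+f$ in $\mathcal D'(B\times I)$, where (2) holds and $f\in L^1_{\rm loc}$.

We always write $M=\varphi(h^+)$. Three operations preserve this class and the data.

*Reflection* replaces $h,A,f,\varphi$ by $-h,-A,-f,-\varphi(-\,\cdot)$.

*Scaling* composes all functions with $(x,t)\mapsto(x_0+rx,t_0+r^{p/\alpha}t)$ and multiplies $A$ by $r^{p-1}$ and $f$ by $r^p$.

*Changing the history* replaces $h$ by a constant $\kappa\in[h^-,h^+]$ for $t\le t_1$. For $t>t_1$ the equation then holds with the source
$$\tilde f(t)=f(t)+\int_{-\infty}^{t_1}K(t-s)(h(s)-\kappa)\,ds,\qquad|\tilde f-f|\le k(t-t_1)\,\|h-\kappa\|_\infty.\tag{10}$$

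Let $\psi\ge0$ be nondecreasing and Lipschitz. We associate with it the convex entropy and the relative entropy
$$\Psi(z)=\int_{h^-}^z\psi(\varphi(s))\,ds,\qquad\Psi(z'|z)=\int_{z'}^z\big(\Psi'(z)-\Psi'(s)\big)\,ds\ge0.$$
Since $0\le\varphi'\le1$,
$$\Psi(z)\ge\int_{\varphi(h^-)}^{\varphi(z)}\psi(s)\,ds\qquad(z\ge h^-).\tag{11}$$
For a cutoff $\chi\in C_c^\infty(B;[0,1])$ put
$$E(t)=\int\Psi(h(t))\chi^p\,dx,\qquad\mathcal R(t)=\int_0^\infty K(s)\int\Psi\big(h(t-s)\,|\,h(t)\big)\chi^p\,dx\,ds.$$
The next lemma is a weak form of the fundamental identity. For $\alpha=1$ it is a form of the chain rule of [2].

**Lemma 1.** *Every normalised solution satisfies*
$$DE+\mathcal R\le-\int A\cdot\nabla(\psi(u)\chi^p)\,dx+\int f\psi(u)\chi^p\,dx\quad\text{in }\mathcal D'(I).\tag{12}$$

*Proof.* By (8), $h-P_\theta h=\operatorname{div}J_\theta A+J_\theta f$ for a.e. $t$ with $[t-\theta,t]\subset I$. We test this with $\psi(u(t))\chi^p=\Psi'(h(t))\chi^p$ and use
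$$\Psi'(z)(z-z')=\Psi(z)-\Psi(z')+\Psi(z'|z).$$
Let $\lambda_\theta=\int_0^\theta\tilde k$. Since $K$ is nonincreasing, $\pi_\theta\ge\lambda_\theta K$ on $(\theta,\infty)$. Hence
$$\frac{E-P_\theta E}{\lambda_\theta}+\int_\theta^\infty K(s)\int\Psi\big(h(t-s)|h(t)\big)\chi^p\,dx\,ds\le-\int\frac{J_\theta A}{\lambda_\theta}\cdot\nabla(\psi(u)\chi^p)+\int\frac{J_\theta f}{\lambda_\theta}\psi(u)\chi^p.$$
As $\theta\to0$, the operators $\lambda_\theta^{-1}J_\theta$ form an approximate identity. The first term equals $\lambda_\theta^{-1}J_\theta DE$ and tends to $DE$ in distributions. The second increases to $\mathcal R$. The right-hand side converges in $L^1_{\rm loc}(I)$, because $A\in L^{p'}_{\rm loc}$, $f\in L^1_{\rm loc}$ and $\psi(u)$ is bounded. ∎

For $\psi(s)=(s-\ell)_+$ we denote the entropy by $\Psi_\ell$, and we put $w=(u-\ell)_+$ and $G(t)=\int|\nabla(w\chi)|^p\,dx$. By (2) and Young's inequality, (12) becomes
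$$DE+cG+\mathcal R\le C\int w^p|\nabla\chi|^p\,dx+\int fw\chi^p\,dx.\tag{13}$$
If $\ell\ge\varphi(h^-)$, then $\tfrac12w^2\le\Psi_\ell(h)\le w\le1$. If moreover $\operatorname{supp}\chi\subset B_1$ and $\ell'>\ell$, this and (3) give
$$(\ell'-\ell)^2y\le2E,\qquad(\ell'-\ell)^py^{1-1/d}\le CG,\qquad\text{where }y(t)=|\{u(t)>\ell',\ \chi=1\}|.\tag{14}$$

## 3 Analysis

**Definition 1.** A function $h\in L^\infty(\Omega_T)$, extended by $h_0$ for $t\le0$, is a *bounded weak solution* of (1) if $u=\varphi(h)\in L^p_{\rm loc}(0,T;W^{1,p}_{\rm loc}(\Omega))$ and $Dh=\operatorname{div}A+f$ in $\mathcal D'(\Omega_T)$.

We require neither a time derivative of $u$ nor approximability by smooth solutions. For $\alpha=1$ the function $h_0$ plays no role.

**Assumption 1.**

- $p\ge2$ and $0<\alpha\le1$;
- $\varphi$ is nondecreasing and $1$-Lipschitz;
- $A$ satisfies (2);
- $|h|,|h_0|,|f|\le H$ for some $H>0$.

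**Theorem 1.** *There is a function $\mathfrak m:(0,1]\to[0,\infty)$ with $\mathfrak m(0+)=0$, depending only on the data and $H$, with the following property. Under Assumption 1, every bounded weak solution satisfies*
$$\operatorname*{ess\,osc}_{Q_r(x_0,t_0)}u\le\mathfrak m(r/R)$$
*whenever $0<r\le R\le1$ and $Q_R(x_0,t_0)\subset\Omega_T$. In particular, $u$ has a continuous representative in $\Omega_T$.*

**Remark 1.** The theorem extends to kernels $k+k_1$ with $k_1\in BV(0,T)$, because $\partial_t(k_1*[h-h_0])$ is bounded and can be moved into $f$. This includes tempered fractional derivatives.

The Lipschitz condition on $\varphi$ cannot be weakened to continuity, even for the Laplacian. Related examples for power nonlinearities are given in [21].

**Theorem 2.** *There are a continuous nondecreasing function $\varphi$ and a bounded weak solution of $\partial_th=\Delta\varphi(h)$ in $\mathbb R^3\times\mathbb R$ such that $\varphi(h)$ has no continuous representative.*

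*Proof.* Let $F(s)=(1+s^4)^{-1/4}$ and $V(s)=10\int_s^\infty\tau(1+\tau^4)^{-9/4}\,d\tau$. Both are bounded and decrease strictly to $0$, and
$$s^{-1}(sF)''=-5s^2(1+s^4)^{-9/4}=\tfrac12sV'.$$
Let $\varphi=F\circ V^{-1}$ on $(0,V(0)]$, extended continuously by constants. For $t<0$ put $h=V(|x|/\sqrt{-t})$, so that $u=F(|x|/\sqrt{-t})$. For $t\ge0$ put $h=0$.

The identity above is the equation for $t<0$. Moreover $\|\nabla u(t)\|_2^2=C\sqrt{-t}$, and $h(t)\to0$ boundedly a.e. as $t\uparrow0$. Hence the equation holds across $t=0$. Finally, $u$ is continuous for $t<0$ with $u(0,t)=1$, while $u=0$ for $t>0$. ∎

The proof of Theorem 1 has five steps.

**Step 1 (pointwise bounds).** A level set of small density in a cylinder yields a pointwise bound. The required density depends on the gap between the levels.

**Step 2 (propagation).** A pointwise bound improves the bound on $h$ at later times along the same axis.

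**Step 3 (convolution).** If low temperatures occur in every cylinder along an axis, then a suitably chosen entropy is small at almost every instant.

**Step 4 (integration).** One fixed level set is then thin on many scales. This forces its density to decay until Step 1 applies, and the oscillation of $h$ is reduced.

**Step 5 (iteration).** We repeat the reduction until the oscillation of $u$ is small.

### 3.1 Step 1: From small density to pointwise bounds

**Lemma 2.** *For $\varepsilon\in(0,1]$ there is $\nu(\varepsilon)\in(0,1)$, depending only on $\varepsilon$ and the data, with the following property. Let $h$ be a normalised solution in $Q=Q_1(0)$ with $|f|\le1$. If $|\{u>\ell\}\cap Q|\le\nu(\varepsilon)|Q|$, then $u\le\ell+\varepsilon$ a.e. in $B_{1/2}\times(-\frac34,-\frac14)$.*

*Proof.* Since $\nu(\varepsilon)<1$, we have $\ell\ge\varphi(h^-)$. Put
$$\ell_j=\ell+(1-2^{-j})\varepsilon,\qquad r_j=\tfrac12+2^{-j-1},\qquad I_j=(-\tfrac34-2^{-j-2},-\tfrac14+2^{-j-2}).$$
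Let $y_j(t)=|\{u(t)>\ell_j\}\cap B_{r_j}|$ and $Y_j=\int_{I_j}y_j$.

Fix $j$ and change the history to $h^-$ for $t\le\inf I_j$. Take $\chi\in C_c^\infty(B_{r_j})$ equal to $1$ on $B_{r_{j+1}}$, and $\xi\in C_c^\infty(I_j;[0,1])$ equal to $1$ on $I_{j+1}$. We may assume that $|\nabla\chi|,|\xi'|\le C2^j$ and that $\operatorname{supp}\xi$ has distance at least $2^{-j-4}$ from $\inf I_j$.

Let $E,G$ correspond to the level $\ell_j$. Then $E=0$ before $I_j$ and $E\le y_j$ on $I_j$. By (10) and (13),
$$\xi\,(DE+cG)\le C^{j+1}y_j\quad\text{on }I_j.$$
Integration and (6) give $\int_{I_{j+1}}G\le C^{j+1}Y_j$. By (6) we also have $D(\xi E)\le F$ on $(-\infty,\sup I_j)$ with $\|F\|_1\le C^{j+1}Y_j$. Since $P_1(\xi E)=0$ there, (9) yields $\xi E\le J_1F$.

Fix $q>1$ with $\tilde k\in L^q(0,1)$. Young's convolution inequality gives $\|E\|_{L^q(I_{j+1})}\le C^{j+1}Y_j$. By (14),
$$\|y_{j+1}\|_{L^q(I_{j+1})}+\int_{I_{j+1}}y_{j+1}^{1-1/d}\le\varepsilon^{-p}C^{j+1}Y_j.$$
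Choose $s\in(0,1)$ with $s(1-\frac1d)+(1-s)q=1$. Hölder's inequality gives
$$Y_{j+1}\le(\varepsilon^{-p}C^{j+1}Y_j)^{1+s/d},$$
and the iteration lemma completes the proof. ∎

### 3.2 Step 2: Propagation forward in time

**Lemma 3.** *For $\varepsilon\in(0,1]$ and $\Lambda\ge1$ there is $\eta\in(0,\varepsilon/2]$, depending only on $\varepsilon$, $\Lambda$ and the data, with the following property. Let $h$ be a normalised solution in $B_1\times(-1,\Lambda')$, where $0\le\Lambda'\le\Lambda$ and $|f|\le\eta$. If*
$$u\le M-\varepsilon\quad\text{a.e. in }B_{1/2}\times(-\tfrac34,-\tfrac14),$$
*then $h\le h^+-\eta$ a.e. in $B_{1/8}\times(-\frac14,\Lambda')$.*

*Proof for $\alpha=1$.* Let $\varepsilon'<\varepsilon/6$ be chosen below, and let $\eta=\frac12(\varepsilon')^{p-1}$. We use (12) with $\chi\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$, and with
$$\psi(s)=\big((M-s+\varepsilon')^{1-p}-\varepsilon^{1-p}\big)_+\quad(s\le M),$$
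extended by a constant for $s>M$.

For $s<M$ with $\psi(s)>0$ we have $\psi^p(\psi')^{1-p}\le C$. Also $|f|\psi\le1$. By (2) and Young's inequality, $E'\le C$. Since $E=0$ on $(-\frac34,-\frac14)$, it follows that $E\le C\Lambda$ on $(-\frac34,\Lambda')$.

On $\{u>M-\varepsilon'\}$, (11) and $p\ge2$ give
$$\Psi(h)\ge\int_{2\varepsilon'}^\varepsilon(s^{-1}-\varepsilon^{-1})\,ds\ge\log\frac{\varepsilon}{2\varepsilon'}-1.$$
Consequently,
$$|\{u(t)>M-\varepsilon'\}\cap B_{1/4}|\le\frac{C\Lambda}{\log(\varepsilon/2\varepsilon')-1}\quad\text{for a.e. }t\in(-\tfrac34,\Lambda').\tag{15}$$

Now let $\ell_j=M-\frac12(1+2^{-j})\varepsilon'$ and $r_j=\frac18(1+2^{-j})$. Define $y_j$ and $\chi$ as in Lemma 2, and put $Y_j=\int_{-3/4}^{\Lambda'}y_j$. The entropy at level $\ell_j$ vanishes on $(-\frac34,-\frac14)$, so no time cutoff is needed. Hence (13) gives
$$\operatorname*{ess\,sup}_{(-3/4,\Lambda')}E+\int_{-3/4}^{\Lambda'}G\le C^{j+1}(\varepsilon')^pY_j.$$
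By (14) and $(\varepsilon')^{p-2}\le1$, both $\operatorname{ess\,sup}y_{j+1}$ and $\int y_{j+1}^{1-1/d}$ are at most $C^{j+1}Y_j$. Therefore $Y_{j+1}\le(C^{j+1}Y_j)^{1+1/d}$, with $C$ independent of $\varepsilon'$.

By (15) we can choose $\varepsilon'$ so small that the iteration lemma applies. Then $u\le M-\varepsilon'/2$ on the required set, and there $h^+-h\ge M-u\ge\eta$.

*Proof for $\alpha<1$.* Let $\kappa=h^+-\eta$. On $B_{1/2}\times(-\frac34,-\frac14)$ we have $h\le h^+-\varepsilon$, and thus $h-\kappa\le-\varepsilon/2$. Elsewhere $h-\kappa\le\eta$. Change the history to $\kappa$ for $t\le-\frac14$. If $\eta$ is small, (10) gives
$$\tilde f\le\eta+\eta k(\tfrac12)-\tfrac\varepsilon4K(\Lambda+1)\le-c_*,\qquad c_*:=\tfrac\varepsilon8K(\Lambda+1),$$
in $B_{1/2}\times(-\frac14,\Lambda')$.

Set $A=0$ and $\tilde f=0$ for $t\le-\frac14$. The modified function, still denoted by $h$, is then a solution in $B_{1/2}\times(-\infty,\Lambda')$. To see this, test the difference of the two sides of the equation with a function of $x$. The result is a distribution supported at $t=-\frac14$. It is the derivative of a continuous function, because $k*(h-\kappa)$ is continuous in time and $A,\tilde f$ are locally integrable. Hence it vanishes.

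We first bound $u$. Let $\ell=\varphi(\kappa)$, so that $w=(u-\ell)_+\le\eta$ and $E=0$ for $t\le-\frac14$. With $J=J_{\Lambda+1}$, (9) and (13) give
$$E+cJG+c_*J\!\int w\chi^p\le CJ\!\int w^p|\nabla\chi|^p.$$
Let $r_j=\frac14(1+2^{-j})$ and $Y_j=\operatorname{ess\,sup}_{t<\Lambda'}J\int_{B_{r_j}}w^p$, and choose $\chi$ as before. For $v=w\chi^p$ we obtain
$$J\Big(\int|\nabla v|^p+\int v\Big)\le(1+c_*^{-1})C^{j+1}Y_j,\qquad\int v\le CE^{1/2}\le C^{j+1}Y_j^{1/2}.$$
By (4), $Y_{j+1}\le(1+c_*^{-1})C^{j+1}Y_j^{1+\vartheta/2}$. Since $Y_0\le C\Lambda\eta^p$, the iteration lemma shows that $u\le\ell$ in $B_{1/4}\times(-\infty,\Lambda')$ if $\eta$ is small.

The function $\varphi$ may be constant near $\kappa$, so $h$ must be bounded separately. Let $\chi\in C_c^\infty(B_{1/4};[0,1])$ be arbitrary. Apply (13) at the level $\ell-\lambda$, where $\lambda>0$, so that now $w\le\lambda$. Since $\tilde f\le0$, (9) gives
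$$\int\lambda^{-1}\Psi_{\ell-\lambda}(h(t))\chi^p\le\lambda^{-1}\Psi_{\ell-\lambda}(\kappa)\int\chi^p+C\Lambda\lambda^{p-1}\int|\nabla\chi|^p.$$
Let $\kappa_0=\min\{z\ge h^-:\varphi(z)=\ell\}\le\kappa$. If $z\ge h^-$ and $\varphi(z)\le\ell$, then $\lambda^{-1}\Psi_{\ell-\lambda}(z)\to(z-\kappa_0)_+$ boundedly as $\lambda\to0$. Thus
$$\int(h(t)-\kappa_0)_+\chi^p\le(\kappa-\kappa_0)\int\chi^p.$$
As $\chi$ is arbitrary, $h\le\kappa$ a.e. in $B_{1/4}\times(-\frac14,\Lambda')$. ∎

### 3.3 Step 3: An entropy bound that is uniform in time

Given $\omega\in(0,1]$, we write from now on
$$\varepsilon_j=2^{-j-2}\omega,\qquad\ell_j=M-\varepsilon_j,\qquad\Psi_j=\Psi_{\ell_j}.$$

**Lemma 4.** *For $\omega,\nu_0,\mu\in(0,1]$ there are $n\in\mathbb N$, $\sigma,\delta\in(0,1)$ and $\Theta\ge1$, depending only on these numbers and the data, with the following property. Let $h$ be a normalised solution in $B_4\times(t_1-\Theta,t_2)$ with $|f|\le\delta$. Let $\kappa\in[h^-,h^+]$ satisfy $\varphi(\kappa)\ge\ell_{n+1}$. Suppose that*

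*(i) $|\{u\le M-\omega/2\}\cap Q|\ge\nu_0|Q|$ for every $Q=Q_\sigma(t)\subset B_4\times(t_1-\Theta,t_2)$;*

*(ii) $e(t):=\int_{B_4}(h(t)-\kappa)_+\,dx\le\delta$ for a.e. $t\in(t_1-\Theta,t_2)$.*

*Then there is $j\le n$ such that*
$$\int_{B_1}\Psi_j(h(t))\,dx\le\mu\,\Psi_j(\kappa)\quad\text{for a.e. }t\in(t_1,t_2).$$

*Proof.* We use parameters $N\ge2$, $\gamma\in(0,1)$ and $L\in\mathbb N$, which are fixed in this order at the end. Constants $C_*$ may depend on the data and on $\omega,\nu_0,N,\gamma$, but not on $L$.

*Choice of the level.* For $0\le i\le n$ let
$$b_i=\Psi_i(\kappa)/\varepsilon_i^p.$$
By (i), $\varphi(h^-)\le\ell_i$, and by hypothesis $\varphi(\kappa)-\ell_i\ge\varepsilon_i/2$. Hence $\varepsilon_i^2/8\le\Psi_i(\kappa)\le\varepsilon_i$. Since $p\ge2$,
$$\tfrac18\le b_i\le\varepsilon_i^{1-p}.$$
Choose $n>2L$ with $2^{n/(L+1)}>32\,\varepsilon_{2L}^{1-p}$, and let $j$ maximise $2^{i/(L+1)}b_i$ over $0\le i\le n$. For $i\le2L$ this quantity is at most $4\varepsilon_{2L}^{1-p}$, which is less than its value at $i=n$. Therefore
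$$j\ge2L+1,\qquad b_i\le2b_j\quad\text{for }j-L-1\le i\le j.\tag{16}$$

*Choice of the time window.* Put
$$\theta=(\gamma b_j)^{1/\alpha},\qquad\tau=N\theta,\qquad\sigma=(\gamma/8)^{1/p},\qquad\delta=\gamma\varepsilon_n^{p-1}.$$
Then $\sigma^{p/\alpha}\le\theta$ and $\tau\le\bar\tau:=N\varepsilon_n^{(1-p)/\alpha}$. By (7) we can choose $\Theta\ge2\bar\tau+2$ such that $\pi_{\theta'}((\Theta,\infty))\le\delta$ for all $\theta'\le\bar\tau$. Since $e\le|B_4|$ at all times, (ii) gives
$$\varepsilon_iP_{\theta'}e\le C\delta\varepsilon_i\le C\gamma\Psi_i(\kappa)\quad\text{a.e. in }(t_1,t_2),\quad\text{for }i\le n,\ \theta'\le\tau.\tag{17}$$
We also have
$$\Psi_i(h)\le\Psi_i(\kappa)\mathbf 1_{\{u>\ell_i\}}+\varepsilon_i(h-\kappa)_+.\tag{18}$$
For the fixed cutoffs used below, the right-hand side of (13) at level $\ell_i$ is at most $C\varepsilon_i^p$, because $|f|\le\varepsilon_i^{p-1}$.

*Dissipation in the window.* Let $\langle\cdot\rangle$ denote the mean over $(t-\tau,t)$. All statements below hold for a.e. $t\in(t_1,t_2)$. Let $E_i,G_i,\mathcal R_i$ correspond to $\ell_i$ and a cutoff in $B_4$ equal to $1$ on $B_2$. By (9), (13), (17) and (18),
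$$J_\tau(cG_i+\mathcal R_i)(t)\le P_\tau E_i(t)+C\tau^\alpha\varepsilon_i^p\le C\varepsilon_i^p(b_i+\tau^\alpha).$$
For $g\ge0$ we have $J_\tau g\ge c\tau^\alpha\langle g\rangle$. Together with (16) and $b_j\le\tau^\alpha/\gamma$, this gives
$$\langle G_i+\mathcal R_i\rangle\le C_*\varepsilon_i^p\qquad(j-L-1\le i\le j).\tag{19}$$

Define
$$y(s)=|\{u(s)>\ell_j\}\cap B_2|,\qquad z(s)=|\{u(s)\le\ell_{j-L}\}\cap B_2|,\qquad z_0=\tfrac12\nu_0|B_\sigma|.$$
For $j-L\le i<j$, (5), Hölder's inequality and (19) yield
$$\langle yz\rangle\le C_*\big\langle|\{\ell_i<u<\ell_{i+1}\}\cap B_2|\big\rangle^{1/p'}.$$
These $L$ layers are disjoint, so one of them has mean measure at most $|B_2|/L$. Thus
$$\langle yz\rangle\le C_*L^{-1/p'}.\tag{20}$$

*Conclusion.* Let $E$ correspond to $\ell_j$ and a cutoff in $B_2$ equal to $1$ on $B_1$. Then
$$DE\le C\varepsilon_j^p,\qquad E\le\Psi_j(\kappa)y+\varepsilon_je,\qquad\theta^\alpha\varepsilon_j^p=\gamma\Psi_j(\kappa).$$
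We claim that
$$E(t)\le\big(CN^{-\alpha}+CN\gamma+C_*L^{-1/p'}\big)\Psi_j(\kappa).\tag{21}$$

Let $\alpha=1$. Disjoint intervals of length $\sigma^p$ fill at least half of $(t-\tau,t)$, so (i) gives $\langle z\rangle\ge z_0$. By (20), $y(s)\le C_*L^{-1/p'}$ for a set of $s\in(t-\tau,t)$ of positive measure. For almost every such $s$ we have $E(t)\le E(s)+C\tau\varepsilon_j^p$ and $\varepsilon_je(s)\le8\gamma\Psi_j(\kappa)$. This proves (21).

Let $\alpha<1$, and put $i=j-L-1\ge L$. Suppose that $z(s)<z_0$ for some $s\in(t-\tau,t)$. By (i), the points $(x,s')\in Q_\sigma(s)$ with
$$u(x,s')\le M-\omega/2\quad\text{and}\quad u(x,s)>\ell_{i+1}$$
form a set of measure at least $\frac12\nu_0|Q_\sigma(s)|$. At such a point $\Psi_i'(h(x,s))\ge\varepsilon_i/2$. Since $\varphi$ is $1$-Lipschitz, $\Psi_i'$ vanishes on $[h(x,s'),h(x,s')+\omega/4]$. Hence
$$\Psi_i\big(h(x,s')\,|\,h(x,s)\big)\ge\varepsilon_i\omega/8.$$
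As $K(s-s')\ge K(1)$, it follows that $\mathcal R_i(s)\ge\varepsilon_i/C_*$.

By (19), the proportion of times in $(t-\tau,t)$ with $z<z_0$ is therefore at most $C_*\varepsilon_i^{p-1}\le C_*2^{-L}$. Together with (20), this gives $\langle y\rangle\le C_*L^{-1/p'}$. Now apply (9) to $E$ with parameter $\theta'$ and average over $\theta'\in(\theta/2,\theta)$. By (7) and (17),
$$E(t)\le\big(CN\langle y\rangle+CN^{-\alpha}+C\gamma\big)\Psi_j(\kappa),$$
which again proves (21).

Finally, choose $N$, then $\gamma$, then $L$, so that each of the three terms in the bracket in (21) is at most $\mu/3$. ∎

### 3.4 Step 4: Decay across scales and reduction of the oscillation

**Lemma 5.** *For $\omega\in(0,1]$ there are $\eta,\rho\in(0,1)$, depending only on $\omega$ and the data, with the following property. Let $h$ be a normalised solution in $B_1\times(-4,0)$ with $|f|\le\eta$ and $\varphi(h^+)-\varphi(h^-)\ge\omega$. Then at least one of the inequalities $h\le h^+-\eta$ and $h\ge h^-+\eta$ holds a.e. in $B_\rho\times(-1,0)$.*

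*Proof.* We fix the constants in the following order.

1. Let $\nu_0=\nu(\omega/4)$. Let $\mu_0\in(0,1)$ be the number specified after (23), which depends only on the data.
2. Let $n_0,\sigma_0,\delta_0,\Theta_0$ be given by Lemma 4 for $\mu=\mu_0$.
3. Let $n_1,\sigma_1,\delta_1,\Theta_1$ be given by Lemma 4 for $\mu=\mu_1:=4^{-d}\delta_0/2$. Put $m=\max\{n_0,n_1\}+1$.
4. Choose $r_0\le\frac1{16}$ with $(4r_0)^{p/\alpha}\max\{\Theta_0,\Theta_1\}\le1$. Put $r_1=2^{-i_0}r_0$, where $i_0$ is specified after (24) in terms of $m$, $\omega$ and the data.
5. Put $\rho_*=r_1\min\{\sigma_0,\sigma_1\}$ and $\rho=\rho_*/8$.
6. Let $\eta$ be the least of $\delta_0$, $\delta_1$ and the number given by Lemma 3 for $\varepsilon=\varepsilon_{m+2}$ and $\Lambda=4\rho_*^{-p/\alpha}$.

*Case 1: some cylinder $Q=Q_r(t)\subset B_1\times(-4,-1)$ with $r\ge\rho_*$ satisfies*
$$|\{u\le M-\omega/2\}\cap Q|<\nu_0|Q|.$$
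Scale $Q$ to $Q_1(0)$ and apply Lemma 2 to the reflected solution. On the smaller cylinder of that lemma we obtain
$$u\ge M-\tfrac34\omega\ge\varphi(h^-)+\varepsilon_{m+2}.$$
Lemma 3, again for the reflected solution, gives $h\ge h^-+\eta$ in $B_\rho\times(-1,0)$.

*Case 2: there is no such cylinder.* Let $r\in[r_1,r_0]$, and fix $\kappa\in[h^-,h^+]$ with $\varphi(\kappa)=\ell_m$. We apply Lemma 4 twice. Hypothesis (i) holds both times, because $4r\sigma_1\ge\rho_*$ and $r\sigma_0\ge\rho_*$.

The first application controls the enthalpy stored above $\kappa$. Scale by $4r$ and use Lemma 4 with $\mu_1$ and with $h^+$ in place of $\kappa$, so that (ii) is trivial. For some $j\le n_1$ and a.e. $t\in(-3,-1)$,
$$(4r)^{-d}\int_{B_{4r}}\Psi_j(h(t))\le\mu_1\Psi_j(h^+)\le\mu_1\varepsilon_j.$$
Since $m\ge j+1$, we have $\Psi_j(h)\ge\frac12\varepsilon_j(h-\kappa)_+$. Hence
$$r^{-d}\int_{B_{4r}}(h(t)-\kappa)_+\le\delta_0\quad\text{for a.e. }t\in(-3,-1).$$

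This is hypothesis (ii) for the second application, in which we scale by $r$ and use $\mu_0$ and $\kappa$. On $\{u>\ell_m\}$ we have $h>\kappa$, and so $\Psi_j(h)\ge\Psi_j(\kappa)>0$ for every $j\le n_0$. We conclude that
$$|\{u(t)>\ell_m\}\cap B_r|\le\mu_0r^d\quad\text{for a.e. }t\in(-2,-1).\tag{22}$$
The level $\ell_m$ is the same for all $r\in[r_1,r_0]$.

We now integrate the entropy inequality at this level. Fix $\xi\in C_c^\infty((-2,-1);[0,1])$ equal to $1$ on $(-\frac74,-\frac54)$, and put
$$w=(u-\ell_m)_+,\qquad Z(r)=r^{-d}\int\xi(t)\int_{B_r}w^p\,dx\,dt.$$
Take a cutoff $\chi$ in $B_r$ equal to $1$ on $B_{r/2}$, with $|\nabla\chi|\le C/r$. We have $0\le E\le|B_r|$ at all times, $D^*\xi\in L^1$ and $|f|\le1$. Testing (13) with $\xi$ therefore gives
$$\int\xi G\le Cr^{d-p}Z(r)+Cr^d.$$
The enthalpy enters only through the last term, which is of lower order.

By (22) and the second inequality in (3), $\int(w\chi)^p\le C\mu_0^{p/d}r^pG$ for a.e. $t\in(-2,-1)$. Thus
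$$Z(r/2)\le C\mu_0^{p/d}\big(Z(r)+r^p\big),\tag{23}$$
where $C$ depends only on the data. We fix $\mu_0$ so that $C\mu_0^{p/d}\le\frac14$. Induction then gives $Z(2^{-i}r_0)\le2^{-i}(|B_1|+1)$ for $0\le i\le i_0$.

The interval $(-\frac74,-\frac54)$ contains at least $\frac14r_1^{-p/\alpha}$ disjoint intervals of length $r_1^{p/\alpha}$. Since $w\ge\varepsilon_{m+1}$ on $\{u>\ell_{m+1}\}$, one of the corresponding cylinders $Q=Q_{r_1}(t)$ satisfies
$$|\{u>\ell_{m+1}\}\cap Q|\le C\,2^{-i_0}\varepsilon_{m+1}^{-p}|Q|.\tag{24}$$
We fix $i_0$ so that $C2^{-i_0}\varepsilon_{m+1}^{-p}\le\nu(\varepsilon_{m+2})$. After scaling $Q$ to $Q_1(0)$, Lemma 2 gives
$$u\le\ell_{m+1}+\varepsilon_{m+2}=M-\varepsilon_{m+2}$$
on the smaller cylinder. Lemma 3 then gives $h\le h^+-\eta$ in $B_\rho\times(-1,0)$. ∎

### 3.5 Step 5: Iteration

*Proof of Theorem 1.* Divide $h,h_0,u,A,f$ by $2H$, and replace $\varphi$ by $\varphi(2H\,\cdot)/(2H)$. This multiplies $c_0$ and $c_1$ by $(2H)^{p-2}$. We may therefore assume that $|h|,|h_0|,|f|\le\frac12$.

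Fix $\omega\in(0,1]$, and let $\eta,\rho$ be as in Lemma 5. All cylinders below have vertex $(x_0,t_0)$. Let $h^+$ and $h^-$ be the essential supremum and infimum of $h$ on $Q_R$, and suppose that
$$\operatorname*{ess\,osc}_{Q_R}u=\varphi(h^+)-\varphi(h^-)\ge\omega.$$
Replace $h$ by $h^-$ for $t\le t_0-R^{p/\alpha}$. The result is a normalised solution in $Q_R$. By the computation (10), its source is bounded by $CR^{-p}$ for $t>t_0-\frac12R^{p/\alpha}$.

Choose $\lambda_0\in(0,1)$ with $8\lambda_0^{p/\alpha}\le1$ and $C\lambda_0^p\le\eta$. After scaling by $\lambda_0R$, Lemma 5 applies. With $\lambda=\rho\lambda_0$ it gives
$$\operatorname*{ess\,osc}_{Q_{\lambda R}}h\le\operatorname*{ess\,osc}_{Q_R}h-\eta.$$
This can be repeated with $\lambda R,\lambda^2R,\dots$ as long as the oscillation of $u$ is at least $\omega$. The oscillation of $h$ is at most $1$, so there are at most $1/\eta$ repetitions. Hence
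$$\operatorname*{ess\,osc}_{Q_r}u<\omega\qquad\text{whenever }\ r/R\le s(\omega):=\lambda^{1+1/\eta}.$$

The number $s(\omega)>0$ depends only on $\omega$, the data and $H$. In the original units, the estimate of the theorem therefore holds with
$$\mathfrak m(s)=2H\inf\big(\{1\}\cup\{\omega\in(0,1]:s\le s(\omega)\}\big),$$
and $\mathfrak m(0+)=0$.

Every point of $\Omega_T$ lies in the interior of arbitrarily small cylinders $Q_r$ to which the estimate applies with one fixed $R$. The essential oscillation of $u$ thus vanishes at every point, and $u$ has a continuous representative. ∎

## 4 Outlook

Coercivity of the enthalpy is enough for continuity of the temperature of bounded solutions when $p\ge2$, with or without fractional memory. The modulus does not depend on the shape of $\beta$. Uniformly bounded solutions of regularised problems are therefore locally equicontinuous, however the singularities of $\beta$ are smoothed, provided coercivity is kept.

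Several questions remain. We have not tried to optimise $\mathfrak m$, and our constants are not shown to be uniform as $\alpha\to1$. For $\alpha=1$ the theorem cannot extend to all $p>1$, in view of the discontinuous solutions in the singular slow range constructed in [21]. We do not know which $p<2$ are admissible for arbitrary $\beta$. Finally, Steps 2 and 3 use a scale-invariant lower bound on $-k'$ when $\alpha<1$, so the full class of $\mathcal{PC}$ kernels considered in [9] would need a further argument.
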